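# Moduli problems for algebraic theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine for which kinds of algebras the Lurie–Pridham theorem holds. Every algebraic theory has, at each of its algebras, a Koszul dual monad whose algebras classify the formal moduli problems defined on connected Artin algebras. They classify all formal moduli problems if and only if the Quillen cohomology of split square zero extensions is a union of polynomial functors. We verify this criterion for splendid operads over any connective commutative ring spectrum, for δ-rings, λ-rings and divided power rings, and, with finite $p$-primary coefficients, for every theory of finite type.

## 1 Introduction

A principle going back to Deligne and Drinfeld says that a deformation problem can be recovered from its tangent complex, once that complex is given the right algebraic structure. When the parameters are commutative Artin algebras in characteristic zero, the structure is a shifted Lie bracket, and the principle is a theorem of Pridham [Pr] and Lurie [DAGX]. Lurie also treats $\mathbb E_n$-algebras. Calaque, Campos and Nuiten [CCN] allow algebras over any connective augmented operad in characteristic zero that is *splendid*, which is a connectivity condition on its bar construction. The tangent complex is then an algebra over the dual operad.

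For commutative rings, more general bases are treated in characteristic zero in [He, Nu, GR]. Brantner and Mathew [BM] settled positive and mixed characteristic by introducing partition Lie algebras, and their work has been extended to coherent bases [BMN] and to nilpotent non-Artin parameters [MA]. For operads, Le Grignou and Roca i Lucio [LR] treat fields of any characteristic and characterize when their comparison functor is an equivalence. They leave open the cases of mixed characteristic and of the integers.

Each of these proofs uses special features of the algebras at hand, such as bar constructions or adic filtrations. This leaves a basic question: *for which notions of algebra is the principle true?* We answer it for arbitrary algebraic theories.

### Statement of results

Call a presentable ∞-category $\mathcal C$ *algebraic* if it comes with a conservative functor $u\colon\mathcal C\to\mathcal S^I$ that preserves limits and sifted colimits. Here $\mathcal S$ denotes spaces and $I$ is a set. These are the ∞-categories of models of many-sorted higher Lawvere theories.

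Fix $B\in\mathcal C$. A *$B$-module* is a spectrum object $M$ of $\mathcal C_{/B}$, and its infinite loop object $B\ltimes M$ is the split square zero extension. Fix also a *coefficient system* (Example 2.6). This is a small stable ∞-category $\mathcal M$ mapping to $B$-modules, with a generating subcategory $\mathcal M_+$ that maps to connective, truncated modules.

An algebra over $B$ is *Artin* if it arises from $B$ by finitely many square zero extensions by objects of $\mathcal M_+$. It is *connected Artin* if only objects of $\Sigma\mathcal M_+$ are used. We write $\mathrm{FMP}$ and $\mathrm{FMP}^c$ for the formal moduli problems on these two classes of algebras. Their tangent complexes lie in $\mathcal D=\mathrm{Ind}(\mathcal M^{\mathrm{op}})$, and $J^\vee\in\mathcal D$ denotes the image of $J\in\mathcal M$. For augmented commutative algebras over a field $k$ and $\mathcal M=\mathrm{Perf}_k$, these are the usual notions: $\mathcal D=\mathrm{Mod}_k$, and $A$ is connected when $\pi_0A=k$.

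Finally, $H^i(A;M)=\pi_{-i}\mathrm{Der}(A,M)$ denotes Quillen cohomology.

**Theorem 1.1.** *Let $\mathcal C$ be an algebraic ∞-category, $B\in\mathcal C$, and $\mathcal M$ a coefficient system.*

1. *There is a monad $\mathbf K$ on $\mathcal D$ that preserves sifted colimits, with $\mathbf K(J^\vee)\simeq\mathrm{Der}(B\ltimes J,-)$ for $J\in\Sigma\mathcal M_+$, such that the tangent complex induces an equivalence*
$$\mathrm{FMP}^c\xrightarrow{\ \sim\ }\mathrm{Alg}_{\mathbf K}.$$
2. *The following are equivalent:*
   - (a) *The tangent complex induces an equivalence $\mathrm{FMP}\to\mathrm{Alg}_{\mathbf K}$.*
   - (b) *The tangent complex $T\colon\mathrm{FMP}\to\mathcal D$ preserves sifted colimits.*
   - (c) *For all Artin $A$, all $M\in\mathcal M$ and all $i$, the functor $J\mapsto H^i(A\ltimes J;M)$ on $\mathcal M_+$ is a union of polynomial subfunctors.*

Polynomiality is meant in the sense of Eilenberg and Mac Lane [EM]. We call $\mathbf K$ the *Koszul dual monad*. Part (1) requires nothing of the theory or of $B$. Part (2) is sharp: when (c) fails, there is no deformation theory in the sense of [DAGX, §1.3], and the tangent complex cannot identify $\mathrm{FMP}$ with the algebras over any operad.

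**Theorem 1.2.** *The conditions of Theorem 1.1(2) hold in the following cases.*

1. *$\mathcal C$ consists of the connective algebras over a splendid connective coloured operad, not necessarily augmented, over any connective $\mathbb E_\infty$-ring. The algebra $B$ and the coefficients are arbitrary.*
2. *$\mathcal C$ consists of connective $\mathbb E_\infty$-rings, or of animated commutative rings, δ-rings, λ-rings, differential rings or divided power pairs. Again $B$ and the coefficients are arbitrary.*
3. *$\mathcal C$ consists of the models of a one-sorted theory with finitely many cells in each dimension, $B$ is terminal, and the homotopy groups of the coefficients are finite $p$-groups.*

Case (1) extends [CCN, Theorem 1.3] to the integers, to the sphere spectrum, and to deformations under an arbitrary algebra. In case (3) the operations need not be linear in any sense.

When there is a candidate for the Koszul dual, one computation identifies it.

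**Theorem 1.3.** *Let $\mathcal B$ be presentable and let $\mathcal B\to\mathcal D$ be conservative and preserve limits and sifted colimits. Suppose that $A\mapsto\mathrm{Der}(A,-)$ lifts to a contravariant functor $\mathfrak D$ from connected Artin algebras to $\mathcal B$, and that $\mathfrak D(B\ltimes J)$ is free on $J^\vee$ for $J\in\Sigma\mathcal M_+$. Then $\mathrm{Alg}_{\mathbf K}\simeq\mathcal B$ over $\mathcal D$.*

This recovers the equivalences of Lurie–Pridham, of [CCN], and of [BM] over a field. It also gives an integral form of the correspondence in [CCN, §3.4] between commutative algebras and moduli problems on Artin Lie algebras.

**Corollary 1.4.** *Let $\mathrm{Nil}$ be the ∞-category of pointed connected nilpotent spaces with finitely many nonzero homotopy groups, all finitely generated. Then $R\mapsto\mathrm{Map}(C^*(-;\mathbb Z),R)$ is an equivalence from augmented derived binomial rings to the functors $\mathrm{Nil}\to\mathcal S$ that preserve the point and pullbacks along $*\to K(\pi,n)$, for $\pi$ finitely generated abelian and $n\ge2$.*

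In general we describe $\mathbf K$ only by the formula in Theorem 1.1, and not by generators and relations.

The proof has two steps. A formal argument shows that (b) is equivalent to an Eilenberg–Moore theorem for the Quillen cohomology of square zero extensions. We then show that this Eilenberg–Moore theorem holds exactly under (c).

Several ingredients come from earlier work. The framework is Lurie's, and the description of $\mathbf K$ follows the construction of partition Lie algebras in [BM, BCN]. Product-preserving presheaves are used in a related way in [He]. The second step is modelled on Dwyer's convergence theorem [Dw]. It uses an estimate of Dold–Puppe type [DP] and a twisted form of Goodwillie's functors $T_n$ [Go]. Lemma 5.3 is akin to Ekedahl's use of polynomial cochains [Ek].

### 1.1 Outline

Section 2 contains the definitions. Section 3 deduces Theorem 1.2 and Corollary 1.4 from the general results. Sections 4 and 5 carry out the two steps above and do not depend on Section 3.

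### 1.2 Conventions

All constructions are ∞-categorical and gradings are homological. We write $\mathrm{Sp}_{\le m}$ for the spectra without homotopy above degree $m$, $\mathrm{map}$ for mapping spectra, $|X_\bullet|$ for geometric realizations and $\mathrm{Tot}$ for totalizations. Abelian groups are regarded as discrete spectra.

## 2 Moduli problems in a deformation context

### 2.1 Artin objects and tangent complexes

We use a variant of the formalism of [DAGX, §1.1].

**Definition 2.1.** A *deformation context* consists of:

- a locally small ∞-category $\mathcal A$ with finite limits;
- a small stable ∞-category $\mathcal M$, with a full subcategory $\mathcal M_+$ that is closed under finite colimits and contains some suspension of each object;
- a functor $E\colon\mathcal M\to\mathcal A$ that preserves finite limits.

For $J\in\mathcal M_+$ and $\eta\colon A\to E(\Sigma J)$, put $A_\eta=A\times_{E(\Sigma J)}*$. We call $A_\eta\to A$ a *square zero extension by $J$*. For $\eta=0$ we get $A_\eta=A\times E(J)$.

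**Definition 2.2.** The ∞-category $\mathrm{Art}$ of *Artin objects* is the smallest full subcategory of $\mathcal A$ that contains $*$ and is closed under square zero extensions. A *formal moduli problem* is a functor $X\colon\mathrm{Art}\to\mathcal S$ such that $X(*)\simeq*$ and all the maps
$$X(A_\eta)\to X(A)\times_{X(E(\Sigma J))}X(*)$$
are equivalences. Replacing $\mathcal M_+$ by $\Sigma\mathcal M_+$ gives the *connected context*, whose formal moduli problems form $\mathrm{FMP}^c$.

The map $A_\eta\times C\to A\times C$ is again a square zero extension. By induction, $\mathrm{Art}$ is closed under finite products and formal moduli problems preserve them. Each $A\in\mathcal A$ defines a formal moduli problem $\mathrm{Spf}(A)=\mathrm{Map}(A,-)$.

Let $\mathcal D\simeq\mathrm{Ind}(\mathcal M^{\mathrm{op}})$ be the ∞-category of exact functors $\mathcal M\to\mathrm{Sp}$, and put $M^\vee=\mathrm{map}(M,-)$. Limits and colimits in $\mathcal D$ are pointwise. Since $\mathcal M$ is obtained from $\mathcal M_+$ by inverting suspension, the functor $V\mapsto\Omega^\infty V|_{\mathcal M_+}$ is fully faithful. Its image consists of the functors $Y\colon\mathcal M_+\to\mathcal S$ with $Y(0)\simeq*$ and $Y(J)\xrightarrow{\sim}\Omega Y(\Sigma J)$; see [HA, 1.4.2.13, 1.4.2.22] and [SAG, C.1.1.7].

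For a formal moduli problem $X$, the functor $X\circ E$ is of this kind. It defines the *tangent complex* $T(X)\in\mathcal D$. We put $\mathrm{Der}(A,-)=T(\mathrm{Spf}A)$, so that $\Omega^\infty\mathrm{Der}(A,M)=\mathrm{Map}(A,E(M))$.

**Lemma 2.3.** *The ∞-category $\mathrm{FMP}$ is presentable. The functor $T$ is conservative and preserves limits and filtered colimits. Its left adjoint sends $J^\vee$ to $\mathrm{Spf}E(J)$ for $J\in\mathcal M_+$.*

*Proof.* Formal moduli problems are the local objects for a set of maps in $\mathrm{Fun}(\mathrm{Art},\mathcal S)$, and they are closed under limits and filtered colimits. A map that is an equivalence at every $E(J)$ is an equivalence at every Artin object, by induction. The last claim is the Yoneda lemma. ∎

**Remark 2.4.** Suppose that $\mathcal M_+$ is generated under extensions by a class of objects closed under suspension. Then it is enough to use these objects in Definition 2.2. Indeed, a fibre sequence $J'\to J\to J''$ factors $*\to E(\Sigma J)$ into extensions $*\to E(\Sigma J')\to E(\Sigma J)$ by $J'$ and by $J''$, and one pastes pullback squares. Thus our definitions include those of [DAGX] and [CCN].

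**Definition 2.5.** A deformation context is *admissible* if:

- (i) each $E(M)$ is a truncated object of $\mathcal A$;
- (ii) the augmented Čech nerve of each square zero extension of Artin objects is a colimit diagram in $\mathcal A$.

By (i), for each $M$ there is an $m$ with $\mathrm{Der}(A,M)\in\mathrm{Sp}_{\le m}$ for all $A$. If a context is admissible, so is its connected context.

**Example 2.6.** Let $\mathcal C$ be algebraic and put $\mathrm{Mod}_B=\mathrm{Sp}(\mathcal C_{/B})$. Applying $u$ to a module $M$ gives a family of spectra $M_b$, indexed by the points $b$ of $u(B)$. We call $M$ *$n$-connective*, or *$m$-truncated*, if all the $M_b$ are.

A *coefficient system* is a pair $\mathcal M_+\subseteq\mathcal M$ as in Definition 2.1, with an exact functor $\mathcal M\to\mathrm{Mod}_B$ that sends each object of $\mathcal M_+$ to a connective, truncated module. The functor need not be fully faithful. We obtain a context with $\mathcal A=\mathcal C_{/B}$ and $E(M)=B\ltimes M$, in which $A\times E(J)=A\ltimes J$.

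This context is admissible. Truncatedness is detected by $u$, which gives (i). If $J$ is connective, then $u(B)\to u(B\ltimes\Sigma J)$ is surjective on $\pi_0$, and so is its base change $u(A_\eta)\to u(A)$. The Čech nerve is therefore a colimit diagram in $\mathcal S^I$, and hence in $\mathcal C_{/B}$.

### 2.2 Polynomial functors

Let $\mathcal N$ be an ∞-category with finite coproducts in which every object maps to the initial object, for instance $\mathcal M_+$. For $F\colon\mathcal N^{\mathrm{op}}\to\mathrm{Sp}$, the *cross effect* $\mathrm{cr}_nF(V_1,\dots,V_n)$ is the total fibre of the cube
$$S\mapsto F\Big(\coprod_{i\in S}V_i\Big),\qquad S\subseteq\{1,\dots,n\}.$$
It vanishes if some $V_i$ is initial. A choice of maps from the $V_i$ to the initial object splits the cube, so that
$$F\Big(\coprod_iV_i\Big)\simeq\bigoplus_S\mathrm{cr}_{|S|}F\big((V_i)_{i\in S}\big).\tag{2.1}$$
Hence $\mathrm{cr}_n$ commutes with homotopy groups and is exact on functors to abelian groups. Moreover, $\mathrm{cr}_nF=0$ implies $\mathrm{cr}_{n+1}F=0$. The decomposition (2.1) also defines the cross effects of a covariant functor from an additive ∞-category to a stable one.

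**Definition 2.7.** A functor $F\colon\mathcal N^{\mathrm{op}}\to\mathrm{Ab}$ is *polynomial* if $\mathrm{cr}_nF=0$ for some $n$. Following [Ku], it is *analytic* if it is a union of polynomial subfunctors.

Equivalently, $F$ is analytic if the subfunctor $\langle x\rangle$ generated by each element $x$ is polynomial.

**Lemma 2.8.** *Polynomial functors are closed under subquotients and extensions. Analytic functors are closed under subquotients and filtered colimits and, if $\mathcal N$ is additive, under extensions.*

*Proof.* All but the last claim follow from the exactness of $\mathrm{cr}_n$. Let $F'\subseteq F$ with $F'$ and $F/F'$ analytic, and let $x\in F(J)$. Choose $n$ such that $\mathrm{cr}_n$ vanishes on the image of $\langle x\rangle$ in $F/F'$. Pull $x$ back along the sum map $J^{\oplus n}\to J$, and let $y$ be the component of the result in $\mathrm{cr}_nF(J,\dots,J)$. Then $y$ lies in $F'\cap\langle x\rangle$, so $\langle y\rangle$ is polynomial.

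For any $f=(f_i)\colon V_1\oplus\dots\oplus V_n\to J$, the component of $f^*x$ in $\mathrm{cr}_nF$ is $(\bigoplus f_i)^*y$. Hence $\mathrm{cr}_n(\langle x\rangle/\langle y\rangle)=0$, and $\langle x\rangle$ is polynomial. ∎

## 3 Examples and applications

### 3.1 Splendid theories

Let $\mathcal C$ be algebraic and $A\in\mathcal C$. Write $L_A\colon\mathcal C_{/A}\to\mathrm{Mod}_A$ for the left adjoint of $A\ltimes-$. Write $\mathcal C_{A/\!/A}$ for the pointed objects of $\mathcal C_{/A}$, and $\Sigma^\infty\colon\mathcal C_{A/\!/A}\to\mathrm{Mod}_A$ for the stabilization. Then $L_A(C)=\Sigma^\infty(A\sqcup C)$. Since filtered colimits commute with finite limits in $\mathcal C$, we have
$$\Omega^{\infty-j}\Sigma^\infty C\simeq\operatorname{colim}_m\Omega^m\Sigma^{m+j}C.$$

The object $\Sigma^mC$ is the realization of a simplicial object that is zero below degree $m$, so $\Sigma^\infty C$ is connective. The functors $M\mapsto M_a$ are jointly conservative, preserve colimits, and are corepresented by the connective modules $L_A(C)$ with $C$ free on one generator. Thus $\mathrm{Mod}_A$ is the ∞-category of modules over a connective ring spectrum with many objects (compare [Sch]), and the notions of Example 2.6 come from its $t$-structure. For $f\colon A\to B$, restriction $f^*$ is $t$-exact. Its left adjoint $f_!$ preserves connectivity, and $f_!L_A\simeq L_B$.

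**Definition 3.1.** The ∞-category $\mathcal C$ is *splendid* if there are integers $c(n)\to\infty$ such that, for every $A\in\mathcal C$, the $n$-th cross effect of $J\mapsto L_A(A\ltimes J)$ takes $c(n)$-connective values on connective $A$-modules.

We have $L_A(A\ltimes J)\simeq L_A(A)\oplus\Sigma^\infty(A\ltimes J)$, so one may use $\Sigma^\infty(A\ltimes J)$ instead.

**Lemma 3.2.** *If $\mathcal C$ is splendid, then condition (c) holds for every $B$ and every coefficient system.*

*Proof.* For $f\colon A\to B$ we have
$$\mathrm{Der}(A\times E(J),M)\simeq\mathrm{map}\big(L_A(A\ltimes f^*J),f^*M\big).$$
If $M$ is $m$-truncated, the $n$-th cross effect lies in $\mathrm{Sp}_{\le m-c(n)}$. So each homotopy group is a polynomial functor of $J$. ∎

In the next two subsections, $\mathcal V$ is a presentably symmetric monoidal stable ∞-category with a set of compact generators. We assume that this set contains the unit, is closed under $\otimes$, and has connective mapping spectra. Let $\mathcal V_{\ge0}$ be its closure under colimits. The main example is $\mathrm{Mod}_R$ for a connective $\mathbb E_\infty$-ring $R$.

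Suppose that $\mathcal C$ has a conservative functor to $\mathcal V_{\ge0}$, or to a power of it, that preserves limits and sifted colimits. Then $\mathcal C$ is algebraic, and the connectivity of a module is that of its underlying object. For $C\in\mathcal C_{A/\!/A}$, let $\overline C$ be the fibre of $C\to A$ in $\mathcal V$. The underlying object of $\Sigma^\infty C$ is
$$\operatorname{colim}_m\Sigma^{-m}\,\overline{\Sigma^mC}.\tag{3.1}$$

### 3.2 Commutative rings with additional structure

**Proposition 3.3.** *Let $\mathcal C$ be presentable, with a conservative functor $\mathcal C\to\mathrm{CAlg}(\mathcal V_{\ge0})$ that preserves limits and colimits. Then $\mathcal C$ is splendid, with $c(n)=n-1$.*

*Proof.* Fix $A$, and consider functors $F$ of a connective module $J$, with values in $A$-module objects of $\mathcal V$. Say that $F$ has *level $s$* if $F(0)=0$ and $\mathrm{cr}_nF$ is $(n+s)$-connective for all $n\ge1$. By (2.1),
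$$\mathrm{cr}_n(F\otimes_AG)\simeq\bigoplus_{S\cup S'=\{1,\dots,n\}}\mathrm{cr}_{|S|}F\otimes_A\mathrm{cr}_{|S'|}G .$$
So functors of level $s\ge0$ are closed under tensor products.

The suspension of $C\in\mathcal C_{A/\!/A}$ is $A\otimes_CA$. The bar construction gives $\overline{\Sigma C}$ a natural exhaustive filtration with graded pieces $(\Sigma\overline C)^{\otimes_Aq}$, for $q\ge1$. Therefore, if $C$ depends on $J$ and $\overline C$ has level $s\ge-1$, then $\overline{\Sigma C}$ has level $s+1$.

The functor $\overline{A\ltimes J}$ is additive and connective, so it has level $-1$. By induction $\overline{\Sigma^m(A\ltimes J)}$ has level $m-1$. By (3.1), $\Sigma^\infty(A\ltimes J)$ has level $-1$. ∎

*Proof of Theorem 1.2(2).* The proposition applies directly to connective $\mathbb E_\infty$-rings. Free commutative rings, δ-rings, λ-rings and differential rings are polynomial rings, and their coproducts are tensor products. So the forgetful functor from the animated objects to $\mathrm{CAlg}(\mathrm{Mod}_{\mathbb Z,\ge0})$ preserves sifted colimits and finite coproducts of free objects, and hence all colimits. It is conservative and preserves limits, as one sees on underlying spaces.

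The free divided power pairs are the surjections $\mathbb Z[X]\langle Y\rangle\to\mathbb Z[X]$. These are flat, and their coproducts are again tensor products. The same argument applies with $\mathcal V=\mathrm{Fun}(\Delta^1,\mathrm{Mod}_{\mathbb Z})$, the pointwise tensor product, and the generators $(\mathbb Z=\mathbb Z)$ and $(\mathbb Z\to0)$. We conclude by Lemma 3.2. ∎

**Example 3.4.** Take animated or $\mathbb E_\infty$-algebras over a field $k$, with $B=k$ and $\mathcal M=\mathrm{Perf}_k$. The partition Lie algebra monads of [BM] preserve sifted colimits. By their construction, they act on $\mathrm{Der}(A,k)$, which is free when $A=k\oplus J$. Theorems 1.1–1.3 therefore identify $\mathrm{FMP}$ with partition Lie algebras. The duality for complete local Noetherian rings proved in [BM] is not needed for this.

### 3.3 Operads

Let $P$ be a coloured operad in $\mathcal V_{\ge0}$, and let $P^\circ$ be obtained from it by discarding the nullary operations. Put
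$$Q=P(1)\circ_{P^\circ}P(1).$$
Following [CCN], call $P$ *splendid* if $Q(r)$ is $c(r)$-connective for a nondecreasing sequence $c(r)\to\infty$. Together with Lemma 3.2, the next result proves Theorem 1.2(1).

**Proposition 3.5.** *If $P$ is splendid, then $\mathcal C=\mathrm{Alg}_P(\mathcal V_{\ge0})$ is splendid, with the same sequence $c$.*

*Proof. Step 1: $P=P^\circ$.* Now $\mathcal C$ is pointed. Modules over the zero algebra are $P(1)$-modules, and $0\ltimes-$ is the restriction functor $\mathrm{triv}$ along $P\to P(1)$ [BaM, HNP]. Hence $L_0=P(1)\circ_P-$, and
$$L_0(\mathrm{triv}\,V)\simeq\bigoplus_{r\ge1}Q_r(V),\qquad Q_r(V)=\big(Q(r)\otimes_{P(1)^{\otimes r}}V^{\otimes r}\big)_{h\Sigma_r}.$$
Let $i\colon0\to A$. We claim that the underlying object of $L_A(C)$ has an exhaustive increasing filtration, natural in $C\in\mathcal C_{/A}$, whose associated graded underlies $i_!L_0(\mathrm{triv}\,C)$.

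Work with $P$-algebras in $\mathrm{Fun}(\mathbb N,\mathcal V)$ under Day convolution. Evaluation at $0$ is symmetric monoidal, with right adjoint $C\mapsto(C\to0\to\cdots)$. The fibre of the unit map out of the constant filtered algebra $C$ is a filtered algebra
$$C^{\mathrm{fil}}=(0\to C=C=\cdots).$$
It maps to the constant filtered algebra $A$, and the colimit of this map is $C\to A$. Its associated graded is a map from an algebra in weight $1$ to an algebra in weight $0$. For weight reasons, this map is naturally the composite $\mathrm{triv}\,C\to0\to A$.

Formula (3.1), applied to $A\sqcup C$, involves only colimits of algebras and colimits and finite limits of underlying objects. It can therefore be evaluated on $C^{\mathrm{fil}}\to A$, and it commutes with the colimit-preserving symmetric monoidal functors $\operatorname{colim}$ and $\mathrm{gr}$. This proves the claim.

Now take $C=A\ltimes J$, whose underlying $P(1)$-module is $A\oplus J$. The $n$-th cross effect of $J\mapsto Q_r(A\oplus J)$ vanishes for $r<n$ and is $c(n)$-connective for $r\ge n$. Since $i_!$ is exact and preserves connectivity, the claim gives the required bound.

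*Step 2: $P$ is arbitrary and $A=P(W)$ is free.* Put $\mathcal C^\circ=\mathrm{Alg}_{P^\circ}(\mathcal V_{\ge0})$ and $A^\circ=P^\circ(W)$. Consider
$$\mathcal C_{A/\!/A}\to\mathcal C^\circ_{A^\circ/\!/A^\circ},\qquad C\mapsto C\times_AA^\circ .$$
This commutes with the functors $C\mapsto\overline C$, which are conservative and preserve limits and sifted colimits. The induced map of monads is
$$\mathrm{fib}\big(P^\circ(W\oplus V)\to P^\circ(W)\big)\to\mathrm{fib}\big(P(W\oplus V)\to P(W)\big).$$
It is an equivalence because $P=P^\circ\oplus P(0)$. So the functor is an equivalence [HA, 4.7.3.16], and the bound at $A$ follows from Step 1.

*Step 3: the general case.* Write $A=|A_\bullet|$, where each $A_q$ is free, with maps $f_q\colon A_q\to A$. Then $A\ltimes J\simeq|A_\bullet\ltimes f_\bullet^*J|$. Hence $L_A(A\ltimes J)$ is, naturally in $J$, the realization of a simplicial module with terms $f_{q!}L_{A_q}(A_q\ltimes f_q^*J)$. Step 2 applies to each term. ∎

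**Example 3.6.** Let $R$ be a commutative ring and $P$ a splendid connective operad over $R$, with $P(0)=0$ and $P(1)=R$. Take $B=0$ and $\mathcal M=\mathrm{Perf}_R$. Then $\mathrm{FMP}\simeq\mathrm{Alg}_{\mathbf K}(\mathrm{Mod}_R)$, and for $1$-connective perfect $J$,
$$\mathbf K(J^\vee)\simeq\bigoplus_{r\ge1}\big(\mathrm BP(r)^\vee\otimes(J^\vee)^{\otimes r}\big)^{h\Sigma_r}.$$
Here $\mathrm BP=Q$ is the bar construction. The sum agrees with the product because its $r$-th term lies in degrees $\le-r$.

**Example 3.7.** In [CCN], $P$ is a connective operad augmented over a bounded connective dg-category $\Bbbk$ of characteristic zero. Take $B=0$, and let $\mathcal M$ consist of the finite cell $\Bbbk$-modules, viewed as trivial algebras. The dual bar construction lifts $\mathrm{Der}$ to algebras over the dual operad $\mathfrak D(P)$ [CCN, §4.1].

On a $1$-connective trivial algebra $J$, the dual bar construction is a product over arities. As in Example 3.6, this product agrees with the sum, which is the free $\mathfrak D(P)$-algebra on $J^\vee$. Theorem 1.3 gives $\mathrm{FMP}^c\simeq\mathrm{Alg}_{\mathfrak D(P)}$ for every such $P$. For splendid $P$ we recover [CCN, Theorem 1.3], and in particular the Lurie–Pridham theorem.

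### 3.4 Theories of finite type

Suppose that the objects of an algebraic ∞-category over $\mathcal S$ carry a natural operation $S^{d-1}\times A^r\to A$. *Attaching a cell* of dimension $d$ and arity $r$ means passing to the ∞-category of objects equipped with an extension of this operation over $D^d\times A^r$. Cells of dimension $0$ are new operations, and cells of dimension $1$ are relations.

We say that $\mathcal C$ has *finite type* if it is the limit of a finite or infinite tower $\cdots\to\mathcal C_1\to\mathcal C_0=\mathcal S$ of cell attachments, with finitely many cells of each dimension. Such a $\mathcal C$ is algebraic, because finite powers of spaces preserve sifted colimits.

*Proof of Theorem 1.2(3).* Call a spectrum *$p$-finite* if it has finitely many nonzero homotopy groups, all finite $p$-groups. Spaces and $p$-finite spectra form an admissible context, and $u$ sends Artin algebras to its Artin objects.

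We first show that $J\mapsto H^i(Y\times\Omega^\infty J;M)$ is analytic on connective $p$-finite spectra, for each Artin space $Y$ and $p$-finite $M$. By Lemma 2.8 we may take $M=\mathbb F_p$. Translation identifies the components of $\Omega^\infty J$ up to homotopy, which gives a natural isomorphism
$$H^i(Y\times\Omega^\infty J;\mathbb F_p)\cong\mathbb F_p^{\,\pi_0J}\otimes H^i(Y\times\Omega^\infty\tau_{\ge1}J;\mathbb F_p).$$
The second factor is polynomial by Lemma 5.3. In the first factor, the functions that kill the $n$-th power of the augmentation ideal of $\mathbb F_p[\pi_0J]$ form a subfunctor with $\mathrm{cr}_n=0$. These subfunctors are exhaustive, because the augmentation ideal of a finite $p$-group is nilpotent. By (2.1), tensor products of polynomial functors are polynomial. This proves the assertion.

Now let $\mathrm{Der}_j$ denote derivations computed in $\mathcal C_j$, so that $\mathrm{Der}=\lim_j\mathrm{Der}_j$ and $\mathrm{Der}_0(C,M)=C^*(uC;M)$. Let the $j$-th cell have dimension $d$ and arity $r$. A map $C\to C'$ in $\mathcal C_j$ is a map in $\mathcal C_{j-1}$, together with a homotopy relative to the boundary between two maps $D^d\times C^r\to C'$. Hence
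$$\mathrm{fib}\big(\mathrm{Der}_j(C,M)\to\mathrm{Der}_{j-1}(C,M)\big)\simeq\Sigma^{-d-1}C^*((uC)^r;M).$$
Since $M$ is truncated, only finitely many cells contribute to $H^i(C;M)$. This group is therefore, naturally in $C$, a finite extension of subquotients of groups $H^*((uC)^r;M)$. Take $C=A\times E(J)$, so that $(uC)^r=(uA)^r\times\Omega^\infty(J^{\oplus r})$, and apply Lemma 2.8. ∎

**Example 3.8.** Let $\mathcal C=\mathcal S$ and $B=*$. With $\mathcal M=\mathrm{Perf}_{\mathbb F_p}$, condition (c) holds, although $H^0(\Omega^\infty J;\mathbb F_p)$ is not polynomial. With $\mathcal M=\mathrm{Perf}_{\mathbb Z}$, it fails. Indeed, $H^0(\Omega^\infty\mathbb Z;\mathbb Z)$ consists of all functions $\mathbb Z\to\mathbb Z$, and only polynomial functions generate polynomial subfunctors.

### 3.5 Nilpotent spaces and binomial rings

We use two results of Kubrak, Shuklin and Zakharov [KSZ]. Derived binomial rings are the algebras over a monad $\mathbf L\mathrm{Bin}$ on $\mathrm{Mod}_{\mathbb Z}$ that preserves sifted colimits and acts naturally on singular cochains. For a $1$-connective perfect complex $J$, the natural map $\mathbf L\mathrm{Bin}(J^\vee)\to C^*(\Omega^\infty J;\mathbb Z)$ is an equivalence. Earlier forms of the second result are due to Ekedahl, Toën and Horel.

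*Proof of Corollary 1.4.* Take $\mathcal C=\mathcal S_*$, $B=*$ and $\mathcal M=\mathrm{Perf}_{\mathbb Z}$. The connected Artin objects are the finite towers of principal fibrations with fibres $K(\pi,n)$, for $n\ge1$ and $\pi$ finitely generated abelian. These are the objects of $\mathrm{Nil}$. By Remark 2.4, the functors in the statement form $\mathrm{FMP}^c$.

Under $\mathcal D\simeq\mathrm{Mod}_{\mathbb Z}$, the object $\mathrm{Der}(A,-)$ is the augmentation ideal of $C^*(A;\mathbb Z)$. By the results just quoted, Proposition 4.5 applies in the connected context, with $\mathcal B$ the ∞-category of augmented derived binomial rings. ∎

## 4 From formal moduli problems to algebras over a monad

In this section the deformation context is arbitrary.

### 4.1 The Eilenberg–Moore criterion

Let $A$ be Artin, $J\in\mathcal M_+$ and $\eta\colon A\to E(\Sigma J)$. For a finite set $S$, use the sum map $\Sigma J^{\oplus S}\to\Sigma J$ to define
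$$A^S=A\times_{E(\Sigma J)}E(\Sigma J^{\oplus S}).$$
This is covariant in $S$, and $A^\emptyset=A_\eta$. For nonempty $S$ the sum map is equivalent to a projection, so $A^S\simeq A\times E(\Sigma J)^{|S|-1}$ is Artin.

Taking $S=[n]$ gives a coaugmented cosimplicial object $A_\eta\to A^\bullet$, a form of the cobar construction. It induces the *Eilenberg–Moore map*
$$\epsilon_\eta\colon|\mathrm{Der}(A^\bullet,-)|\to\mathrm{Der}(A_\eta,-).$$

**Lemma 4.1.** *A functor $Y\colon\mathrm{Art}\to\mathcal S$ that preserves finite products is a formal moduli problem if and only if $Y(A_\eta)\to\mathrm{Tot}\,Y(A^\bullet)$ is an equivalence for all $\eta$.*

*Proof.* There is a map, natural in $S$,
$$Y(A^S)\to Y(A)\times_{YE(\Sigma J)}YE(\Sigma J^{\oplus S}).$$
For nonempty $S$ it is an equivalence, because $Y$ preserves pullbacks along projections. The coaugmented cosimplicial object $0\to\Sigma J^{\oplus[\bullet]}$ is split, since it is the Čech conerve of the map $0\to\Sigma J$, which has a retraction. Hence $\mathrm{Tot}\,YE(\Sigma J^{\oplus[\bullet]})\simeq Y(*)$. It follows that
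$$\mathrm{Tot}\,Y(A^\bullet)\simeq Y(A)\times_{YE(\Sigma J)}Y(*),$$
compatibly with the maps from $Y(A_\eta)$. ∎

**Theorem 4.2.** *The functor $T\colon\mathrm{FMP}\to\mathcal D$ preserves sifted colimits if and only if every $\epsilon_\eta$ is an equivalence. In that case $T$ is monadic.*

*Proof.* By Lemma 4.1, $\mathrm{Spf}(A_\eta)$ is the realization of $\mathrm{Spf}(A^\bullet)$ in $\mathrm{FMP}$. This gives the forward implication. Monadicity follows from Lemma 2.3 and the Barr–Beck theorem [HA, 4.7.3.5].

For the converse, let $\mathcal P\subseteq\mathrm{Fun}(\mathrm{Art},\mathcal S)$ consist of the functors that preserve finite products. By [HTT, §5.5.8], $\mathcal P$ is presentable and its sifted colimits are pointwise. Moreover, each object is a sifted colimit of objects $\mathrm{Spf}(C)$, and $\mathrm{Spf}(A)\sqcup\mathrm{Spf}(C)\simeq\mathrm{Spf}(A\times C)$. By Lemma 4.1, $\mathrm{FMP}$ is the localization of $\mathcal P$ at the maps
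$$q_\eta\colon|\mathrm{Spf}(A^\bullet)|\to\mathrm{Spf}(A_\eta).$$
Denote the localization functor by $\ell$.

Let $\lambda\colon\mathrm{Fun}(\mathcal M_+,\mathcal S)\to\mathcal D$ be left adjoint to the inclusion, and define
$$\partial\colon\mathcal P\to\mathcal D,\qquad\partial Y=\lambda(Y\circ E).$$
This functor preserves sifted colimits and restricts to $T$ on $\mathrm{FMP}$. In particular, $\partial q_\eta=\epsilon_\eta$.

Let $\mathcal W$ be the class of maps $f$ in $\mathcal P$ such that $\partial(f\sqcup\mathrm{id}_Z)$ is an equivalence for every $Z\in\mathcal P$. It is enough to test this on $Z=\mathrm{Spf}(C)$. The map $q_\eta\sqcup\mathrm{id}_{\mathrm{Spf}(C)}$ is $q_{\eta'}$, where $\eta'$ is the composite $A\times C\to A\to E(\Sigma J)$. By hypothesis, $\mathcal W$ therefore contains every $q_\eta$.

The class $\mathcal W$ contains the equivalences, satisfies two-out-of-three, and is closed under sifted colimits of arrows. It is closed under finite coproducts, since $f\sqcup g=(f\sqcup\mathrm{id})\circ(\mathrm{id}\sqcup g)$. Hence it is closed under all colimits of arrows. It is also closed under cobase change: the cobase change of $f\colon Y\to Y'$ along $Y\to Z$ is the pushout of arrows $\mathrm{id}_Z\leftarrow\mathrm{id}_Y\to f$.

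So $\mathcal W$ is strongly saturated, and by [HTT, 5.5.4.15] it contains every unit map $Y\to\ell Y$. We obtain $\partial Y\simeq T(\ell Y)$ for all $Y\in\mathcal P$. For a sifted diagram $(X_\alpha)$ in $\mathrm{FMP}$, with colimit $Y$ in $\mathcal P$, this gives
$$\operatorname{colim}T(X_\alpha)\simeq\partial Y\simeq T(\ell Y).$$
Since $\ell Y$ is the colimit in $\mathrm{FMP}$, the result follows. ∎

The following consequence is proved in [GR] for commutative rings in characteristic zero.

**Corollary 4.3.** *If $T$ preserves sifted colimits, then every groupoid object in $\mathrm{FMP}$ is effective, and the target of every map is the realization of its Čech nerve. If moreover $\mathcal A$ is pointed, then $\Omega\colon\mathrm{FMP}\to\mathrm{Grp}(\mathrm{FMP})$ is an equivalence.*

*Proof.* The first two assertions hold in the stable ∞-category $\mathcal D$, and $T$ is conservative and preserves pullbacks and realizations. If $\mathcal A$ is pointed, then so is $\mathrm{FMP}$, and we apply them to groupoids on the zero object. ∎

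### 4.2 Recognizing the monad

Say that a presentable ∞-category is *algebraic over $\mathcal D$* if it has a conservative functor to $\mathcal D$ that preserves limits and sifted colimits.

**Lemma 4.4.** *Let $\Theta\colon\mathcal B'\to\mathcal B$ be a functor over $\mathcal D$ between ∞-categories that are algebraic over $\mathcal D$. If $\Theta$ preserves the free object on $J^\vee$ for each $J\in\Sigma\mathcal M_+$, then $\Theta$ is an equivalence.*

*Proof.* By [HA, 4.7.3.16], it suffices to show that the induced map of monads is an equivalence. Both monads preserve sifted colimits, so it is enough to write each $V\in\mathcal D$ as a sifted colimit of such objects $J^\vee$. The functor $\Omega^\infty V$ on $\Sigma\mathcal M_+$ preserves finite products, so it is a sifted colimit of corepresentable functors. Now apply the functor $\lambda$ of the connected context. ∎

**Proposition 4.5.** *Suppose that $T$ preserves sifted colimits, and let $\mathcal B$ be algebraic over $\mathcal D$. Let $\mathfrak D\colon\mathrm{Art}^{\mathrm{op}}\to\mathcal B$ lift $A\mapsto\mathrm{Der}(A,-)$. Suppose that the canonical map $J^\vee\to\mathrm{Der}(E(J),-)$ exhibits $\mathfrak D(E(J))$ as free for each $J\in\Sigma\mathcal M_+$. Then*
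$$\mathfrak g\mapsto\mathrm{Map}_{\mathcal B}(\mathfrak D(-),\mathfrak g)$$
*is an equivalence $\mathcal B\to\mathrm{FMP}$ over $\mathcal D$.*

*Proof.* Extend $\mathfrak D$ to a functor $\mathcal P\to\mathcal B$ that preserves sifted colimits [HTT, 5.5.8.15]. Its composite to $\mathcal D$ agrees with $\partial$ on $\mathrm{Art}^{\mathrm{op}}$, and hence everywhere. Its restriction $\Theta\colon\mathrm{FMP}\to\mathcal B$ is therefore a functor over $\mathcal D$ with $\Theta(\mathrm{Spf}A)\simeq\mathfrak D(A)$. By Lemmas 2.3 and 4.4, $\Theta$ is an equivalence. Finally,
$$X(A)\simeq\mathrm{Map}(\mathrm{Spf}A,X)\simeq\mathrm{Map}(\mathfrak D(A),\Theta X),$$
which identifies the inverse. ∎

## 5 Cohomology of square zero extensions

From now on the context is admissible. By Example 2.6, the following result contains Theorem 1.1.

**Theorem 5.1.** *Theorem 1.1 holds in every admissible deformation context, with $B\ltimes J$ read as $E(J)$ and $A\ltimes J$ as $A\times E(J)$. Conditions (a), (b) and (c) are also equivalent to:*

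- (d) *Every Eilenberg–Moore map $\epsilon_\eta$ is an equivalence.*

We fix $M\in\mathcal M$ and an integer $m$ such that $\mathrm{Der}(-,M)$ takes values in $\mathrm{Sp}_{\le m}$.

### 5.1 Extensions by connected modules

**Lemma 5.2.** *Let $X$ be an $n$-fold cosimplicial object of $\mathrm{Sp}_{\le j}$ such that $X^{q_1,\dots,q_n}=0$ whenever some $q_i=0$. Then the totalization of its diagonal lies in $\mathrm{Sp}_{\le j-n}$.*

*Proof.* For $n=1$ we have $\mathrm{Tot}_0X=0$, and the fibre of $\mathrm{Tot}_qX\to\mathrm{Tot}_{q-1}X$ is a summand of $\Omega^qX^q$. So $\mathrm{Tot}\,X\in\mathrm{Sp}_{\le j-1}$. In general, since $\Delta^{\mathrm{op}}$ is sifted, we may totalize one variable at a time. ∎

**Lemma 5.3.** *For every Artin $A$ and every $i$, the functor $J\mapsto H^i(A\times E(\Sigma J);M)$ on $\mathcal M_+$ is polynomial.*

*Proof.* Put $G(J)=\mathrm{Der}(A\times E(J),M)$. Let $J_\bullet$ be the Čech nerve of $0\to\Sigma J$, so that $J_q\simeq J^{\oplus q}$. The map $A\to A\times E(\Sigma J)$ is the square zero extension by $J$ classified by the second projection, and its Čech nerve is $A\times E(J_\bullet)$. By admissibility, $G(\Sigma J)\simeq\mathrm{Tot}\,G(J_\bullet)$, naturally in $J$. Hence
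$$\mathrm{cr}_nG(\Sigma J^1,\dots,\Sigma J^n)\simeq\mathrm{Tot}\ \mathrm{cr}_nG(J^1_\bullet,\dots,J^n_\bullet)$$
for $J^1,\dots,J^n\in\mathcal M_+$. By Lemma 5.2 this lies in $\mathrm{Sp}_{\le m-n}$, so its $\pi_{-i}$ vanishes for $n>m+i$. ∎

**Proposition 5.4.** *Condition (d) implies condition (c).*

*Proof.* For $\eta=0$, the coaugmented cosimplicial object $A\times E(J)\to A^\bullet$ is natural in $J$. Condition (d) writes $\mathrm{Der}(A\times E(J),M)$ as the sequential colimit of the skeleta of $|\mathrm{Der}(A^\bullet,M)|$. Each skeleton is a finite colimit of functors
$$J\mapsto\mathrm{Der}(A\times E(\Sigma J^{\oplus r}),M).$$
By Lemmas 5.3 and 2.8, its homotopy groups are polynomial. So $H^i(A\times E(J);M)$ is a filtered colimit of polynomial functors. ∎

### 5.2 Convergence

For the converse we must also handle extensions that are not split. We resolve each $A^S$ by split extensions of $A_\eta$. The twisting is then recorded in the face maps, which belong to a larger category than $\mathcal M_+$.

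**Proposition 5.5.** *Let $A_\eta\to A$ be a square zero extension of Artin objects by $J$. If the functors $N\mapsto H^i(A_\eta\times E(N);M)$ on $\mathcal M_+$ are analytic for all $i$, then $\epsilon_\eta$ is an equivalence at $M$.*

*Proof.* Consider the pullback-preserving functor
$$\Psi\colon\mathcal M_{/\Sigma J}\to\mathcal A,\qquad\Psi(N\to\Sigma J)=A\times_{E(\Sigma J)}E(N).$$
For $N\in\mathcal M_+$, let $z(N)$ be the object $N\xrightarrow{0}\Sigma J$. Then $\Psi z(N)\simeq A_\eta\times E(N)$, naturally in $N$.

Let $\mathcal N\subseteq\mathcal M_{/\Sigma J}$ be the full subcategory on the objects equivalent to some $z(N)$. It has finite coproducts, which $z$ preserves, and each of its objects maps to the initial object. Put
$$F=\mathrm{Der}(\Psi(-),M)\colon\mathcal N^{\mathrm{op}}\to\mathrm{Sp}_{\le m}.$$

*Step 1: each $\pi_jF$ is analytic on $\mathcal N$.* Let $V=(N\to\Sigma J)$ lie in $\mathcal N$. Its fibre $V'\simeq N\oplus J$ lies in $\mathcal M_+$. There is a map $e\colon z(V')\to V$ which induces equivalences
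$$\mathrm{Map}(N',V')\simeq\mathrm{Map}(z(N'),V)$$
for all $N'\in\mathcal M_+$.

Let $x\in\pi_jF(V)$. By these equivalences, the restriction of $\langle x\rangle$ along $z$ is the subfunctor of $\pi_jF\circ z$ generated by $e^*x$. This is polynomial by hypothesis. Since $z$ is essentially surjective and preserves finite coproducts, $\langle x\rangle$ is polynomial too.

*Step 2: the cofibre of $\epsilon_\eta$ in terms of $F$.* Let $W$ be the terminal object of $\mathcal M_{/\Sigma J}$, so that $A^S=\Psi(W^{\oplus S})$. Let $W_\bullet$ be the Čech nerve of $0\to W$. The object $W_q$ has underlying object $J^{\oplus q}$ and maps to $W_0=0$, so it lies in $\mathcal N$.

For any $G\colon\mathcal N^{\mathrm{op}}\to\mathrm{Sp}$ and any finite set $S$, define
$$G^\sharp(S)=\mathrm{Tot}\,G(W_\bullet^{\oplus S}),\qquad\gamma(G)=\mathrm{cofib}\big(|G^\sharp([\bullet])|\to G^\sharp(\emptyset)\big).$$
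The functor $\gamma$ is exact.

Direct sums commute with pullbacks in $\mathcal M$, so $W_\bullet^{\oplus S}$ is the Čech nerve of $0\to W^{\oplus S}$. Its image under $\Psi$ is the Čech nerve of $A_\eta\to A^S$. This last map is a square zero extension by $J^{\oplus S}$, classified by the projection to $E(\Sigma J^{\oplus S})$. By admissibility, $\mathrm{Der}(A^S,M)\simeq F^\sharp(S)$, naturally in $S$. So $\gamma(F)$ is the cofibre of $\epsilon_\eta$ at $M$.

*Step 3: two properties of $\gamma$.* A colimit over $\Delta_{\le n-1}^{\mathrm{op}}$ can be computed over the poset of nonempty subsets of $[n-1]$ [HA, 1.2.4.17]. Hence $\gamma(G)$ is the sequential colimit of the total cofibres of the $n$-cubes $S\mapsto G^\sharp(S)$, for $S\subseteq[n-1]$. The total cofibre of an $n$-cube of spectra is the $n$-fold suspension of its total fibre. Therefore
$$\gamma(G)\simeq\operatorname{colim}_n\ \Sigma^n\,\mathrm{Tot}\ \mathrm{cr}_nG(W_\bullet,\dots,W_\bullet).\tag{5.1}$$
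This has two consequences.

- (α) If $G$ takes values in $\mathrm{Sp}_{\le j}$, then $\gamma(G)\in\mathrm{Sp}_{\le j}$. This follows from Lemma 5.2, because $W_0=0$.
- (β) If $G$ is an analytic functor to abelian groups, then $\gamma(G)=0$. For polynomial $G$, the terms of (5.1) vanish for large $n$. An analytic $G$ is a filtered union of polynomial subfunctors, and totalization of cosimplicial abelian groups commutes with filtered colimits.

*Step 4: conclusion.* By Step 1 and (β), we have $\gamma(\pi_jF)=0$ for all $j$. Since $F=\tau_{\le m}F$ and $\gamma$ is exact, descending induction gives $\gamma(F)\simeq\gamma(\tau_{\le j}F)$ for every $j\le m$. By (α), $\gamma(F)$ lies in $\mathrm{Sp}_{\le j}$ for every $j$. So $\gamma(F)=0$. ∎

### 5.3 Proofs of the main theorems

*Proof of Theorem 5.1.* Theorem 4.2 shows that (b) is equivalent to (d). Propositions 5.4 and 5.5 show that (d) is equivalent to (c).

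The connected context is admissible, and it satisfies (c) by Lemma 5.3. So $T\colon\mathrm{FMP}^c\to\mathcal D$ preserves sifted colimits and is monadic. Let $\mathbf K$ be the resulting monad. It preserves sifted colimits, and by Lemma 2.3 it sends $J^\vee$ to $\mathrm{Der}(E(J),-)$ for $J\in\Sigma\mathcal M_+$. This proves part (1).

The functor in (a) is the restriction $\mathrm{FMP}\to\mathrm{FMP}^c\simeq\mathrm{Alg}_{\mathbf K}$, which commutes with tangent complexes. So (a) implies (b). Conversely, suppose that (b) holds. Then $\mathrm{FMP}$ and $\mathrm{FMP}^c$ are both algebraic over $\mathcal D$. For $J\in\Sigma\mathcal M_+$, restriction preserves the free object $\mathrm{Spf}E(J)$. By Lemma 4.4 it is an equivalence. ∎

*Proof of Theorem 1.3.* By Theorem 5.1, the tangent complex of the connected context preserves sifted colimits. Proposition 4.5, applied in that context, gives $\mathcal B\simeq\mathrm{FMP}^c\simeq\mathrm{Alg}_{\mathbf K}$. ∎

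## References

[BaM] M. Basterra, M. Mandell, *Homology and cohomology of $E_\infty$ ring spectra*, Math. Z. 249 (2005).

[BCN] L. Brantner, R. Campos, J. Nuiten, *PD operads and explicit partition Lie algebras*, arXiv:2104.03870.

[BM] L. Brantner, A. Mathew, *Deformation theory and partition Lie algebras*, arXiv:1904.07352.

[BMN] L. Brantner, K. Magidson, J. Nuiten, *Formal integration of derived foliations*, arXiv:2502.05257.

[CCN] D. Calaque, R. Campos, J. Nuiten, *Moduli problems for operadic algebras*, arXiv:1912.13495.

[DAGX] J. Lurie, *Derived algebraic geometry X: Formal moduli problems*, 2011.

[DP] A. Dold, D. Puppe, *Homologie nicht-additiver Funktoren. Anwendungen*, Ann. Inst. Fourier 11 (1961).

[Dw] W. Dwyer, *Strong convergence of the Eilenberg–Moore spectral sequence*, Topology 13 (1974).

[Ek] T. Ekedahl, *On minimal models in integral homotopy theory*, Homology Homotopy Appl. 4 (2002).

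[EM] S. Eilenberg, S. Mac Lane, *On the groups $H(\Pi,n)$, II*, Ann. of Math. 60 (1954).

[Go] T. Goodwillie, *Calculus III: Taylor series*, Geom. Topol. 7 (2003).

[GR] D. Gaitsgory, N. Rozenblyum, *A study in derived algebraic geometry, Volume II*, AMS, 2017.

[HA] J. Lurie, *Higher algebra*, 2017.

[He] B. Hennion, *Tangent Lie algebra of derived Artin stacks*, J. Reine Angew. Math. 741 (2018).

[HNP] Y. Harpaz, J. Nuiten, M. Prasma, *Tangent categories of algebras over operads*, Israel J. Math. 234 (2019).

[HTT] J. Lurie, *Higher topos theory*, Princeton University Press, 2009.

[KSZ] D. Kubrak, G. Shuklin, A. Zakharov, *Derived binomial rings I: integral Betti cohomology of log schemes*, arXiv:2308.01110.

[Ku] N. Kuhn, *Generic representations of the finite general linear groups and the Steenrod algebra I*, Amer. J. Math. 116 (1994).

[LR] B. Le Grignou, V. Roca i Lucio, *A new approach to formal moduli problems*, arXiv:2306.07227.

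[MA] S. Marlasca Aparicio, *Nilpotent deformation theory via ultrasolid algebra*, arXiv:2610.20801.

[Nu] J. Nuiten, *Koszul duality for Lie algebroids*, Adv. Math. 354 (2019).

[Pr] J. Pridham, *Unifying derived deformation theories*, Adv. Math. 224 (2010).

[SAG] J. Lurie, *Spectral algebraic geometry*, 2018.

[Sch] S. Schwede, *Stable homotopy of algebraic theories*, Topology 40 (2001).
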